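\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ls}{\mathsf L}
\newcommand{\ts}{\mathsf t}
\newcommand{\bs}{\mathsf b}
\newcommand{\dt}{\partial_\tau}
\newcommand{\ep}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\par\smallskip}

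\begin{document}

\title[Stable big bang formation with Yang--Mills and $p$-form fields]{Stable big bang formation for gravity coupled to scalar, Yang--Mills and $p$-form fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local, large data criterion for the formation of big bang singularities, without symmetry or analyticity, for the Einstein equations coupled to scalar, Yang--Mills and $p$-form fields with exponential dilaton couplings. It covers the subcritical regime of Damour, Henneaux, Rendall and Weaver and, apart from finitely many points, its boundary. For neutral scalars without potential, we deduce that, with finitely many exceptions, a Kasner solution of a subcritical theory is stable if and only if all its wall forms are non-negative. We also obtain open sets of data that form spikes, and stable big bangs for the Einstein--Yang--Mills--Higgs equations on every closed manifold.
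\end{abstract}

\maketitle

\section{Introduction}

Gravitational theories with a Lagrangian of the form
\begin{equation}\label{Lag}
R_g-|D\phi|_g^2-2V(\phi)-\sum_{j}e^{2\lambda_j\cdot\phi}|F_j|_g^2
\end{equation}
describe a metric $g$ in $n+1\geq4$ dimensions, scalar fields $\phi\in\R^m$, a Yang--Mills field $F_0$ and closed $r_j$-forms $F_j$, $j\geq1$. Among them are the Einstein--dilaton--$p$-form systems of string cosmology and the bosonic sector of the Standard Model coupled to gravity. When $V=0$, they admit the \emph{Kasner solutions}
\begin{equation}\label{Kasner}
g=-dt^2+\sum_a t^{2p_a}(dx^a)^2,\quad \phi=-q\ln t,\quad F_j=0,\qquad \sum_a p_a=\sum_a p_a^2+|q|^2=1,
\end{equation}
on $(0,\infty)\times\T^n$. The heuristics of Belinskii, Khalatnikov and Lifshitz (BKL) and their successors \cite{BKL,DHN} predict that the fate of the singularity at $t=0$ under perturbation is decided by the signs of the gravitational, electric and magnetic \emph{walls}
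\begin{equation}\label{walls}
\sum_d p_d+p_c-p_a-p_b\ \ (a\neq b),\qquad \sum_{a\in I}p_a+\lambda_j\cdot q\ \ (|I|=r_j-1),\qquad \sum_{a\notin I}p_a-\lambda_j\cdot q\ \ (|I|=r_j),
\end{equation}
where $I\subset\{1,\dots,n\}$ and $r_0=2$. Exponents at which all walls are positive are called \emph{subcritical}, as is a theory that admits such exponents.

Extending work of Andersson and Rendall \cite{AR}, Damour, Henneaux, Rendall and Weaver \cite{DHRW} constructed analytic solutions with prescribed subcritical asymptotics for these theories. Their solutions have the expected number of free functions, but the construction does not show that this behaviour occurs for an open set of Cauchy data. The first results of that kind are due to Rodnianski and Speck \cite{RS1,RS2}. Fournodavlos, Rodnianski and Speck \cite{FRS} then proved the stability of every subcritical Kasner solution of the vacuum and Einstein--scalar field equations. For a scalar field there are now also localized stability theorems \cite{BO,BOZ,Zheng}, a large data criterion \cite{OPR}, a localized version of it \cite{FG}, and complete asymptotics \cite{FGR}. For gauge fields, the closest result known to us is that of An, He and Shen \cite{AHS}, which includes a Maxwell field with $n=3$ and $\lambda=0$.

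All of these theorems require the walls to be strictly positive. If a wall vanishes, arbitrarily small perturbations can bounce off it, and one expects \emph{spikes} at exceptional points that miss the bounce. Bounces and spikes have been analyzed under symmetry assumptions; see for example \cite{Li1,Li2,RW}. Their status without symmetry is raised in \cite[\S1.3]{DHRW}.\footnote{The title of the very recent preprint \cite{New} announces a proof of the BKL conjecture. We have not been able to consult it in full, and nothing below depends on it.}

The purpose of this article is to establish stable big bang formation for the theories \eqref{Lag}, both in the subcritical regime and on its boundary. The precise statement is Theorem \ref{main}. It applies to data on a ball, requires no proximity to a background solution, and allows the Kasner exponents to coincide. Section \ref{apps} contains three applications.
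\begin{enumerate}[(1)]
\item For a subcritical theory with neutral scalars and $V=0$, a Kasner solution outside a finite set is stable if and only if all the walls \eqref{walls} are non-negative (Theorem \ref{class}).
\item Near a non-exceptional Kasner solution with exactly one vanishing wall, spikes form for an open set of data (Theorem \ref{spikes}).
\item The Einstein--Yang--Mills--Higgs equations have stable big bangs on every closed manifold (Theorem \ref{YMH}).
\end{enumerate}
The Chern--Simons and Chapline--Manton couplings that are also allowed in \cite{DHRW} are not treated here.

We combine the harmonic time coordinate of cosmological billiards \cite{DHN} with the Fermi transported frame and structure coefficients of \cite{FRS}. Adding a multiple of the momentum constraint, as in \cite{FS}, produces a symmetric hyperbolic system with a quadratic nonlinearity; a related formulation with a different time function appears in \cite{FG}. High derivatives are handled by the interpolation method of \cite{RS2,FRS}. As in the work of Li \cite{Li1,Li2}, each derivative is allowed to cost a small power of $t$, and the dynamics along a time line is treated as an ODE with integrable errors.

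When a wall vanishes, the linearization of this ODE gives no decay. We use instead the identity \eqref{mono}, which shows that the monotonicity familiar from the billiard picture survives without symmetry and without diagonalizing the second fundamental form. It confines the solution regardless of whether, or when, a given time line bounces.

\section{Preliminaries}

\subsection{Indices, forms and constants}
Greek letters are spacetime indices, $i$ is a spatial coordinate index, and $a,b,c,d$ are indices of a spatial orthonormal frame $e_a$ with coframe $e^a$. Repeated tensor indices are summed. We write $\partial^\ell u$ for the array of spatial coordinate derivatives of order $\ell$, $\Bb_r$ for the closed ball of radius $r$ in $\R^n$, and $\T^n=(\R/2\pi\mathbb Z)^n$.

Spatial $r$-forms are identified with their frame components in $\Lambda^r\R^n$, where the $e^I$, $|I|=r$, are orthonormal. The interior product $\iota_a$ is adjoint to $e^a\wedge$. For a symmetric matrix $K$, we let $K^{[r]}=K_{ab}\,e^a\wedge\iota_b$ act on $\Lambda^r\R^n$. The symbol $u*v$ denotes a bilinear expression with constant coefficients. Constants $C,c>0$, including those implicit in $\lesssim$ and $O(\cdot)$, may always depend on the theory.

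\subsection{The field equations}
Let $\mathsf G$ be a compact Lie group acting orthogonally on $\R^m$, $m\geq0$, with an invariant inner product on its Lie algebra $\mathfrak g$. The scalars are \emph{neutral} if the action is trivial. We assume that the vectors $\lambda_j\in\R^m$ and the potential $V$ are $\mathsf G$-invariant, and that
\[
V(\phi)=\sum_l V_l(\phi)e^{2\nu_l\cdot\phi}
\]
is a finite, possibly empty, sum with polynomial $V_l$. Let $A$ be a connection on the trivial bundle with covariant derivative $D$ and curvature $F_0$. If $\mathsf G$ is trivial, everything that refers to $A$ or to $j=0$ is omitted. With $|F|^2_g=\frac1{r!}F_{\mu_1\dots\mu_r}F^{\mu_1\dots\mu_r}$, the field equations of \eqref{Lag} are
\begin{gather}
\mathrm{Ric}_{\mu\nu}=D_\mu\phi\cdot D_\nu\phi+\tfrac{2V}{n-1}g_{\mu\nu}+\sum_je^{2\lambda_j\cdot\phi}\Bigl(\ip{\iota_\mu F_j}{\iota_\nu F_j}_g-\tfrac{r_j-1}{n-1}|F_j|_g^2g_{\mu\nu}\Bigr),\label{Ein}\\
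D^\mu D_\mu\phi=V'(\phi)+\sum_j\lambda_je^{2\lambda_j\cdot\phi}|F_j|_g^2,\label{sca}\\
D^\mu(e^{2\lambda_0\cdot\phi}\iota_\mu F_0)=J(\phi,D\phi),\qquad dF_j=0,\quad \nabla^\mu(e^{2\lambda_j\cdot\phi}\iota_\mu F_j)=0\quad(j\geq1),\label{forms}
\end{gather}
where $\ip{J(u,v)}{\zeta}=\zeta u\cdot v$ for $\zeta\in\mathfrak g$.

On a spacelike hypersurface with \emph{past} pointing unit normal $e_0$ and induced metric $h$, we set $k=-\frac12\mathcal L_{e_0}h$, $\theta=\tr k$, $\dot\phi=D_{e_0}\phi$ and $E_j=\iota_{e_0}F_j$. We let $B_j$ be the pullback of $F_j$, and bars refer to $h$. \emph{Initial data} are smooth fields $(h,k,\phi,\dot\phi,A,E_j,B_j)$ such that $B_0$ is the curvature of $A$, the other $B_j$ are closed, the Gauss laws contained in \eqref{forms} hold, and
\begin{align}
\bar R+\theta^2-|k|^2&=|\dot\phi|^2+D_a\phi\cdot D_a\phi+2V+\sum_je^{2\lambda_j\cdot\phi}(|E_j|^2+|B_j|^2),\label{ham}\\
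\bar\nabla_b\theta-\bar\nabla_ak_{ab}&=\dot\phi\cdot D_b\phi+\sum_je^{2\lambda_j\cdot\phi}\ip{E_j}{\iota_bB_j}.\label{mom}
\end{align}
Open sets of data are understood relative to these constraints.

\subsection{Walls and admissible Kasner points}
Let $\mathbb P$ be the space of pairs $P=(K,\pi)$ consisting of a symmetric $n\times n$ matrix and a vector in $\R^m$, with $|P|^2=K_{ab}K_{ab}+|\pi|^2$. We identify $(p,q)$ with the \emph{diagonal} element $(\mathrm{diag}\,p,q)$. The DeWitt form
\[
\Gc(P,P')=K_{ab}K'_{ab}-\tr K\tr K'+\pi\cdot\pi'
\]
is Lorentzian, and $\Gc(P,P)=|P|^2$ when $\tr K=0$. We call $P$ a \emph{Kasner point} if $\tr K=1$ and $\Gc(P,P)=0$. It is \emph{flat} if $K$ has the eigenvalues $(0,\dots,0,1)$.

Next, consider tuples $W=(S,\Ec_j,\Bc_j)$ with $S_{abc}=-S_{bac}$, $\Ec_j\in\Lambda^{r_j-1}\R^n$ and $\Bc_j\in\Lambda^{r_j}\R^n$, where the forms are $\mathfrak g$-valued for $j=0$. We use the norm
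\[
|W|^2=\tfrac14S_{abc}S_{abc}+\sum_j(|\Ec_j|^2+|\Bc_j|^2),
\]
and define a symmetric, block diagonal operator $\Ls=\Ls(P)$, linear in $P$, by
\begin{gather*}
(\Ls S)_{abc}=\tr K\,S_{abc}-K_{ad}S_{dbc}-K_{bd}S_{adc}+K_{cd}S_{abd},\\
\Ls\Ec_j=(K^{[r_j-1]}+\lambda_j\cdot\pi)\Ec_j,\qquad \Ls\Bc_j=(\tr K-K^{[r_j]}-\lambda_j\cdot\pi)\Bc_j.
\end{gather*}
For diagonal $P$, this operator is diagonal in the standard basis with entries \eqref{walls}. By rotation, the eigenvalues of $\Ls(P)$ are in general the walls evaluated at $\pi$ and the eigenvalues of $K$. They include the eigenvalues of
\[
H=H(P)=(\tr K)\,\id-K.
\]
Note also that $\Ls(\id,0)\geq0$, since we assume $1\leq r_j\leq n$. A Kasner point $P$ is \emph{subcritical} if $\Ls(P)>0$. It is \emph{admissible} if
\begin{enumerate}[(i)]
\item $\Ls(P)\geq0$,
\item there is a $\xi\in\mathbb P$ with $\Ls(\xi)>0$ and $\Gc(P,\xi)>0$, and
\item $\nu_l\cdot\pi<1$ for all $l$.
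\end{enumerate}

\begin{lem}\label{alg}
\begin{enumerate}[(a)]
\item Subcritical Kasner points satisfy (i) and (ii).
\item Flat Kasner points satisfy (i) but not (ii). All other Kasner points have $H>0$.
\item Suppose $\Ls(\xi)>0$ for some $\xi\in\mathbb P$, as is the case in a subcritical theory. Then only finitely many diagonal Kasner points satisfy (i) but not (ii).
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take $\xi=P-c(\id,0)$ with $c>0$ small. For (b), the Kasner relations give $p_a<1$ unless $P$ is flat. At the flat point with $p_n=1$, the walls are non-negative by inspection, while $\Gc(P,\xi)=-H(\xi)_{nn}<0$ whenever $\Ls(\xi)>0$.

For (c), let $P$ be such a point. The cone $\{\Ls\geq0\}$ is the closure of $\{\Ls>0\}$, so $\Gc(P,\cdot)\leq0$ on it. Let $\mathcal F$ be the space of diagonal elements annihilated by every wall that vanishes at $P$. For small $\zeta\in\mathcal F$, both $P\pm\zeta$ lie in the cone, and hence $\Gc(P,\mathcal F)=0$. Any Kasner point $P'\in\mathcal F$ then satisfies $|P-P'|^2=\Gc(P-P',P-P')=0$. Thus $P$ is determined by the set of walls that vanish at it.
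\end{proof}

\section{A symmetric hyperbolic formulation}

\subsection{Gauge and variables}
We say that a solution is in \emph{harmonic gauge} if
\[
g=-N^2d\tau^2+h,\qquad \Box_g\tau=0,\qquad A(\dt)=0,
\]
where $\tau$ increases to the past, so that $e_0=N^{-1}\dt$. The condition on $\tau$ says that $\sqrt{\det h}/N$ is independent of $\tau$. We set $K_{ab}=Nk(e_a,e_b)$ and $\pi=N\dot\phi$, and we Fermi transport the frame. Then
\begin{equation}\label{gauge}
\dt\ln N=-\tr K,\qquad \dt\phi=\pi,\qquad \dt e_a^i=K_{ab}e_b^i.
\end{equation}
The initial lapse $N>0$ and the initial orthonormal frame can be chosen freely. Our unknown is $U=(P,W,Y)$, where $P=(K,\pi)$, the tuple $W=(S,\Ec_j,\Bc_j)$ is given by
\[
S_{abc}=Nh([e_a,e_b],e_c),\qquad \Ec_j=Ne^{\lambda_j\cdot\phi}E_j,\qquad \Bc_j=Ne^{\lambda_j\cdot\phi}B_j,
\]
and $Y=(X,y,z,v,\alpha,\Ac,\psi)$ is given by
\begin{gather*}
X_a^i=Ne_a^i,\qquad y=Ne^{-\lambda_0\cdot\phi},\qquad z=y\phi,\qquad v_l^{(d)}=N^2e^{2\nu_l\cdot\phi}\phi^{\otimes d}\quad(0\leq d\leq\deg V_l),\\
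\alpha_a=X_a\ln N,\qquad \Ac_a=A(X_a),\qquad \psi_a=D_{X_a}\phi.
\end{gather*}
Here $X_a=X_a^i\partial_i$. Observe that $N^2V$ and $N^2V'$ are linear functions of $v$. We also use the abbreviations
\[
\Gamma_{abc}=\tfrac12(S_{abc}-S_{bca}+S_{cab}),\qquad \ts_a=S_{abb},\qquad \bs_{ab}=S_{acd}S_{bdc},\qquad Z_a=\alpha_a-\ts_a.
\]
By Koszul's formula, $\Gamma_{abc}=Nh(\bar\nabla_{e_a}e_b,e_c)$ and $\Gamma_{bab}=-\ts_a$. The Kasner solution \eqref{Kasner} is in harmonic gauge with $N=t=t_0e^{-\tau}$, $P=(p,q)$ and $W=0$.

\subsection{Evolution equations}

\begin{prop}\label{evol}
Every solution in harmonic gauge satisfies
\begin{align}
\dt K_{ab}={}&X_c\Gamma_{(ab)c}-X_{(a}Z_{b)}+\tfrac14S_{cda}S_{cdb}-\tfrac12S_{acd}S_{bcd}-\tfrac12\bs_{ab}+\ts*(S,\alpha)-\psi_a\cdot\psi_b\notag\\
&-\tfrac{2N^2V}{n-1}\delta_{ab}-\sum_j\Bigl(\ip{\iota_a\Bc_j}{\iota_b\Bc_j}-\ip{\iota_a\Ec_j}{\iota_b\Ec_j}-\tfrac{r_j-1}{n-1}(|\Bc_j|^2-|\Ec_j|^2)\delta_{ab}\Bigr),\label{eK}\\
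\dt\pi={}&X_a\psi_a+(\Ac_a-\ts_a)\psi_a-N^2V'-\sum_j\lambda_j(|\Bc_j|^2-|\Ec_j|^2),\label{epi}\\
\dt S_{abc}={}&-(\Ls S)_{abc}+X_aK_{bc}-X_bK_{ac},\label{eS}\\
\dt\Ec_j={}&-\Ls\Ec_j+\iota_aX_a\Bc_j+(S,\psi,\Ac)*\Bc_j-\delta_{j0}J(z,\psi),\label{eE}\\
\dt\Bc_j={}&-\Ls\Bc_j+e^a\wedge X_a\Ec_j+(S,\psi,\Ac)*\Ec_j,\label{eB}
\end{align}
and, with $v_l^{(-1)}=0$,
\begin{equation}\label{eY}
\begin{aligned}
\dt X_a^i&=-H_{ab}X_b^i,&\qquad \dt y&=-(\tr K+\lambda_0\cdot\pi)y,\\
\dt z&=-(\tr K+\lambda_0\cdot\pi)z+y\pi,& \dt v_l^{(d)}&=-2(\tr K-\nu_l\cdot\pi)v_l^{(d)}+\pi*v_l^{(d-1)},\\
\dt\alpha_a&=-H_{ab}\alpha_b-X_a\tr K,& \dt\Ac_a&=-H_{ab}\Ac_b+y\Ec_{0,a},\\
\dt\psi_a&=-H_{ab}\psi_b+X_a\pi+\Ac_a\pi+\Ec_{0,a}z.
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{etb}
\dt\ts_a=-H_{ab}\ts_b+X_a\tr K-X_bK_{ab},\qquad \dt\bs=-H\bs-\bs H+S*XK.
\end{equation}
\end{prop}
\begin{proof}
The equations \eqref{eY} follow from \eqref{gauge}, $[\dt,X_a]=-H_{ab}X_b$ and $\dt A=NE_0$. Differentiating $[e_a,e_b]=N^{-1}S_{abc}e_c$ in $\tau$ gives \eqref{eS}. In terms of the matrices $S_a=(S_{abc})_{b,c}$, we have $(\Ls S)_a=H_{ad}S_d-[K,S_a]$. The commutator drops out of the equations for $\ts_a=\tr S_a$ and $\bs_{ab}=\tr(S_aS_b)$, which yields \eqref{etb}.

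The term $\theta k$ in the ADM evolution equation for $k$ is cancelled by $\dt N$, so that
\[
\dt K_{ab}=N^2\bar R_{ab}-N\bar\nabla_a\bar\nabla_bN-N^2\mathrm{Ric}_{ab}.
\]
Since $e_aN=\alpha_a$, we have $N\bar\nabla_a\bar\nabla_bN=X_a\alpha_b-\Gamma_{abc}\alpha_c$, and the definition of curvature gives
\begin{equation}\label{ricci}
N^2\bar R_{ab}=X_c\Gamma_{abc}+X_a\ts_b-\alpha_c\Gamma_{abc}-\alpha_a\ts_b-\Gamma_{abd}\ts_d-\Gamma_{cad}\Gamma_{dbc}.
\end{equation}
Splitting $\Gamma_{cad}=-S_{a(cd)}-\frac12S_{cda}$ into its symmetric and antisymmetric parts in $c,d$, we find
\begin{equation}\label{GG}
-\Gamma_{cad}\Gamma_{dbc}=\tfrac14S_{cda}S_{cdb}-\tfrac12S_{acd}S_{bcd}-\tfrac12\bs_{ab}.
\end{equation}
Inserting \eqref{Ein} and symmetrizing gives \eqref{eK}. Equation \eqref{epi} is \eqref{sca} multiplied by $N^2$. Finally, \eqref{forms} gives, in coordinates,
\begin{equation}\label{maxwell}
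\dt B_j=\bar d(NE_j),\qquad \dt\bigl(\sqrt{\det h}\,e^{2\lambda_j\cdot\phi}E_j^{i_2\dots i_{r_j}}\bigr)=\partial_i\bigl(N\sqrt{\det h}\,e^{2\lambda_j\cdot\phi}B_j^{ii_2\dots i_{r_j}}\bigr).
\end{equation}
For $j=0$, the spatial derivatives are gauge covariant and the second right-hand side has the extra term $-N\sqrt{\det h}\,J(\phi,D^{i_2}\phi)$. Passing to frame components, and using \eqref{gauge} and $X_a(\lambda_j\cdot\phi)=\lambda_j\cdot\psi_a$, we obtain \eqref{eE} and \eqref{eB}.
\end{proof}

We abbreviate \eqref{eK}--\eqref{eY} as
\begin{equation}\label{sysB}
\dt U=\mathsf B^aX_aU+\mathsf Q(U),
\end{equation}
where the $\mathsf B^a$ are constant matrices and $\mathsf Q$ is a quadratic polynomial with $\mathsf Q(P,0,0)=0$.

\subsection{Symmetrization}

\begin{prop}
Every solution in harmonic gauge also satisfies a system
\begin{equation}\label{sysA}
\dt U=\mathsf A^aX_aU+\mathsf R(U),
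\end{equation}
where $\mathsf R$ is a quadratic polynomial and the constant matrices $\mathsf A^a$ are symmetric for a constant inner product $\ip{\cdot}{\cdot}_*$.
\end{prop}
\begin{proof}
By \eqref{eS}, \eqref{eY} and \eqref{etb},
\[
\dt\Gamma_{abc}=X_cK_{ab}-X_bK_{ac}+K*S,\qquad \dt Z_a=-X_bK_{ab}-H_{ab}Z_b+2(X_bK_{ab}-X_a\tr K).
\]
By \eqref{mom}, the last bracket equals $K*(S,\alpha)+\pi*\psi+\sum_j\Ec_j*\Bc_j$. We make this substitution and keep all other equations. The map $(S,\alpha)\mapsto(\Gamma,Z)$ is a linear isomorphism, so
\[
|U|_*^2=|K|^2+\tfrac12|\Gamma|^2+|Z|^2+|\pi|^2+|\psi|^2+\sum_j(|\Ec_j|^2+|\Bc_j|^2)+|(X,y,z,v,\Ac)|^2
\]
is positive definite. The bilinear form $\ip{U}{\mathsf A^aU'}_*$ equals
\[
K_{bc}\Gamma'_{bca}-K_{ab}Z'_b+\pi\cdot\psi'_a+\sum_j\ip{\Ec_j}{\iota_a\Bc'_j}
\]
plus the same expression with $U$ and $U'$ interchanged.
\end{proof}

Fix $C_1\geq1$ such that $|\zeta_a\ip{U}{\mathsf A^aU}_*|\leq C_1|\zeta||U|_*^2$, and consider a region
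\begin{equation}\label{lens}
|x-x_0|\leq R(1+e^{-\sigma\tau})\qquad\text{on which}\qquad C_1|X|<R\sigma e^{-\sigma\tau}.
\end{equation}
Its lateral boundary is spacelike, and the flux through it has a favourable sign. Hence any smooth solution of $\dt f=\mathsf A^aX_af+G$ satisfies, on the time slices of this region,
\begin{equation}\label{energy}
\frac{d}{d\tau}\int|f|_*^2\,dx\leq C\|\partial X\|_{L^\infty}\int|f|_*^2\,dx+2\int\ip{f}{G}_*\,dx.
\end{equation}

\begin{rem}\label{uniq}$\;$
\begin{enumerate}[(i)]
\item Applying \eqref{energy} to their difference shows that two smooth solutions of \eqref{sysA} with the same initial values agree on the region \eqref{lens}, provided one of them satisfies the bound on $X$. By \eqref{gauge}, $U$ and the initial values of $N$ and $\phi$ determine all the fields.
\item On $\T^n$, Cauchy stability for the symmetric hyperbolic system \eqref{sysA} carries over to the field equations in harmonic gauge. Indeed, by (i) and Lemma \ref{local}, the set of times up to which a smooth solution of \eqref{sysA} arises from a solution of the field equations is open and closed.
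\end{enumerate}
\end{rem}

\subsection{The wall identities}
All terms that will be shown to decay exponentially are controlled by
\[
\varrho=|X||\partial U|+|Y|+|\ts|+|\bs|.
\]

\begin{prop}\label{wallid}
Suppose $|U|\leq3$. Then, for every $\xi\in\mathbb P$,
\begin{align}
\Gc(\dt P,\xi)&=\ip{\Ls(\xi)W}{W}+O(|\xi|\varrho),\label{mono}\\
\Gc(P,P)+|W|^2&=O(\varrho),\label{shell}\\
\dt W&=-\Ls(P)W+O(|W|^2+\varrho).\label{Weq}
\end{align}
\end{prop}
\begin{proof}
Equation \eqref{Weq} restates \eqref{eS}--\eqref{eB}. By \eqref{ricci} and \eqref{GG}, $N^2\bar R=-\frac14S_{abc}S_{abc}+O(\varrho)$, so \eqref{ham} gives \eqref{shell}.

Let $\xi=(\Xi,\chi)$. The terms in \eqref{eK} and \eqref{epi} that are not $O(\varrho)$ are quadratic in $S$, in $\Bc_j$ or in $\Ec_j$. Those in $S$ contribute
\[
\tfrac14\bigl(\Xi_{ab}S_{cda}S_{cdb}-2\Xi_{ab}S_{acd}S_{bcd}+\tr\Xi\,S_{abc}S_{abc}\bigr)=\tfrac14(\Ls(\xi)S)_{abc}S_{abc}
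\]
to $\Gc(\dt P,\xi)$. For the others we use $\Gc((\id,0),\xi)=(1-n)\tr\Xi$ and the fact that $\ip{\iota_a\Bc}{\iota_a\Bc}=r|\Bc|^2$ for an $r$-form. Dropping the index $j$, the magnetic terms contribute
\[
-\ip{\Xi^{[r]}\Bc}{\Bc}+\bigl(r\tr\Xi-(r-1)\tr\Xi-\lambda\cdot\chi\bigr)|\Bc|^2=\ip{\Ls(\xi)\Bc}{\Bc},
\]
and the electric terms contribute
\[
\ip{\Xi^{[r-1]}\Ec}{\Ec}+\bigl(-(r-1)\tr\Xi+(r-1)\tr\Xi+\lambda\cdot\chi\bigr)|\Ec|^2=\ip{\Ls(\xi)\Ec}{\Ec}.\qedhere
\]
\end{proof}

\section{Big bang formation}

\subsection{Choice of constants}\label{const}
Fix a compact set $\Kc\subset\mathbb P$ of admissible Kasner points. From now on, constants may also depend on $\Kc$. By compactness, for each $P_0\in\Kc$ there is a $\xi_0$ with
\begin{equation}\label{xi}
|\xi_0|=1,\qquad \Ls(\xi_0)\geq c,\qquad \Gc(P_0,\xi_0)\geq c.
\end{equation}
By Lemma \ref{alg}(b), conditions (i) and (iii), and the identity $1+\lambda_0\cdot q=(1-p_a)+(p_a+\lambda_0\cdot q)$, there is a $\sigma>0$ such that the damping coefficients
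\begin{equation}\label{damp}
H,\qquad \tr K+\lambda_0\cdot\pi,\qquad 2(\tr K-\nu_l\cdot\pi)
\end{equation}
are at least $4\sigma$ on $\Kc$. We set $\delta=\sigma/4$ and
\[
\Dc_T=\{(\tau,x)\,|\,0\leq\tau<T,\ |x|\leq1+e^{-\sigma\tau}\}.
\]
Norms at time $\tau$ are taken over the corresponding slice of $\Dc_T$.

Let $u$ be obtained from $U$ by replacing $X$ with $\hat X=e^{2\sigma\tau}X$. Apart from its own linear equation, $X$ enters \eqref{sysB} and \eqref{sysA} only as the coefficient of the derivatives. These systems therefore become
\begin{align}
\dt u&=e^{-2\sigma\tau}\mathsf B^a\hat X_a^i\partial_iu+\hat{\mathsf Q}(u),\label{hatB}\\
\dt u&=e^{-2\sigma\tau}\mathsf A^a\hat X_a^i\partial_iu+\hat{\mathsf R}(u),\label{hatA}
\end{align}
with quadratic polynomials $\hat{\mathsf Q}$ and $\hat{\mathsf R}$. By Proposition \ref{evol}, the Jacobian $\hat{\mathsf Q}'(P,0,0)$ is block triangular. Its diagonal blocks are $0$ for $P$, $-\Ls(P)$ for $W$, $2\sigma-H$ for $\hat X$, and the negatives of \eqref{damp} for the remaining variables. For $P_0\in\Kc$, its spectrum thus lies in $(-\infty,0]$, and compactness yields a $C_0\geq1$ such that
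\[
|\exp(\tau\hat{\mathsf Q}'(P_0,0,0))|\leq C_0e^{\delta\tau/2},\qquad \tau\geq0.
\]
Using Gronwall's inequality, we fix $\eta\in(0,1)$ such that, along any continuous curve $u(\tau)$ that stays within $2\eta$ of a point $(P_0,0,0)$ with $P_0\in\Kc$,
\begin{enumerate}[(A)]
\item the coefficients \eqref{damp} are at least $3\sigma$, and $|\tr K-1|\leq\frac12$;
\item the solution operator of $\dt f=\hat{\mathsf Q}'(u(\tau))f$ from $\tau'$ to $\tau\geq\tau'$ has norm at most $C_0e^{\delta(\tau-\tau')}$.
\end{enumerate}

\begin{rem}
In the time $t=e^{-\tau}$, \eqref{hatA} is a Fuchsian system, and we solve it towards the singular time by separating decaying from convergent components, as in \cite{BOO}. The existence theorem of \cite{BOO} does not apply here. It requires small data, and a singular term that is definite on the decaying components.
\end{rem}

\subsection{Preliminary estimates}

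\begin{prop}\label{lyap}
Suppose $P_0\in\Kc$, $0<\mu\leq1$, and that along a line $[0,T)\times\{x\}$ a solution in harmonic gauge satisfies
\[
|U|\leq3,\qquad |\tr K-1|\leq\tfrac12,\qquad \varrho\leq\mu^2e^{-2\sigma\tau},\qquad |P(0)-P_0|+|W(0)|\leq\mu.
\]
Then, along this line and uniformly in $T$,
\[
|P-P_0|+|W|+\int_0^T|W|^2\,d\tau\lesssim\mu.
\]
\end{prop}
\begin{proof}
Integrating \eqref{mono} gives
\begin{equation}\label{monoint}
\Gc(P(\tau)-P(0),\xi)=\int_0^\tau\ip{\Ls(\xi)W}{W}\,d\tau'+O(|\xi|\mu^2).
\end{equation}
We use this with three choices of $\xi$, all of which satisfy $\Ls(\xi)\geq0$.

At $\tau=0$, \eqref{shell} implies that $2\Gc(P,P_0)=\Gc(P,P)-\Gc(P-P_0,P-P_0)=O(\mu^2)$. The choice $\xi=P_0$ then gives $\Gc(P,P_0)\geq-C\mu^2$ for all $\tau$. Write $P=(\tr K)P_0+\zeta$, where $\zeta$ is trace-free. Then
\[
\Gc(P,P)=2\tr K\,\Gc(P,P_0)+|\zeta|^2,
\]
and \eqref{shell} yields $|\zeta|^2+|W|^2\lesssim\mu^2$.

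The choice $\xi=(\id,0)$, for which $\Gc(P,\xi)=(1-n)\tr K$, gives $\tr K\leq1+C\mu$. Finally, the choice $\xi=\xi_0$ from \eqref{xi} gives
\[
(\tr K-1)\,\Gc(P_0,\xi_0)\geq c\int_0^\tau|W|^2\,d\tau'-C\mu.
\]
Since $\Gc(P_0,\xi_0)\geq c$, it follows that $\tr K\geq1-C\mu$ and that the integral is $O(\mu)$.
\end{proof}

\begin{prop}\label{high}
There is a $\beta>0$ with the following property. Suppose $u$ is a smooth solution of \eqref{hatA} on $\Dc_T$ with $|u|\leq3$, $C_1|X|<\sigma e^{-\sigma\tau}$ and $|\partial u|\leq M_1e^{\delta'\tau}$, where $0\leq\delta'\leq\sigma$. Then, for every $\ell\geq2$,
\[
\|u(\tau)\|_{H^\ell}\leq C\bigl(\ell,M_1,\|u(0)\|_{H^\ell}\bigr)\,e^{\max\{\beta,\ell\delta'\}\tau}.
\]
\end{prop}
\begin{proof}
Let $\Nc^2=1+\int|\partial^\ell u|_*^2\,dx$. As $u$ is bounded, \eqref{interpH} gives $\|u\|_{H^\ell}\lesssim\Nc$ and $\|u\|_{H^{\ell-1}}\lesssim\Nc^{1-1/\ell}$. Since $\hat{\mathsf R}$ is quadratic,
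\[
\dt\partial^\ell u=\mathsf A^aX_a\partial^\ell u+\hat{\mathsf R}'(u)\partial^\ell u+G,\qquad G=e^{-2\sigma\tau}\sum_{\ell'=1}^{\ell}\partial^{\ell'}u*\partial^{\ell+1-\ell'}u+\sum_{\ell'=1}^{\ell-1}\partial^{\ell'}u*\partial^{\ell-\ell'}u.
\]
Every factor in $G$ carries a derivative, so \eqref{prod} applied to $\partial u$ gives
\[
\|G\|_{L^2}\lesssim e^{\delta'\tau}\bigl(e^{-2\sigma\tau}\Nc+\Nc^{1-1/\ell}\bigr).
\]
Let $\beta_0$ bound the $*$-operator norm of $\hat{\mathsf R}'(u)$ for $|u|\leq3$. This number does not depend on $\ell$. By \eqref{energy} and Young's inequality,
\[
\Nc'\leq(\beta_0+1+Ce^{-\sigma\tau})\Nc+Ce^{\ell\delta'\tau},
\]
and the claim follows from Gronwall's inequality with $\beta=\beta_0+2$.
\end{proof}

\subsection{Global existence and asymptotics}
Fix an even integer $\ell_0>n+4$ with $\ell_0\delta\geq\beta$. It depends only on the theory and on $\Kc$.

\begin{thm}\label{main}
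Suppose $\Kc$ is a compact set of admissible Kasner points and $M>0$. Then there exist $\ep_0,C>0$ such that the following holds. If initial data, a lapse and an orthonormal frame on $\Bb_2$ satisfy
\begin{equation}\label{hyp}
\|U(0)\|_{H^{\ell_0}}\leq M\quad\text{and}\quad \ep:=\sup_{x\in\Bb_2}\operatorname{dist}\bigl(U(0,x),\Kc\times\{0\}\times\{0\}\bigr)\leq\ep_0,
\end{equation}
then they generate a unique smooth solution of \eqref{Ein}--\eqref{forms} in harmonic gauge on $\Dc_\infty$. Moreover:
\begin{enumerate}[(a)]
\item With $\ep_1=\sup_{\Bb_2}|(W,Y)(0)|$, we have on $\Dc_\infty$
\[
|P(\tau,x)-P(0,x)|+|W|\leq C\sqrt\ep,\qquad \varrho\leq C\ep_1e^{-2\sigma\tau}.
\]
\item For every $x\in\Bb_1$, $P(\tau,x)$ has a limit $P_\infty(x)$ as $\tau\to\infty$, $W(\tau,x)\to0$, and $\theta^{-1}(k_{ab},\dot\phi)$ converges to a Kasner point.
\item On $\Dc_\infty$,
\[
\theta\geq\frac{e^{\tau/2}}{2N(0,x)}\quad\text{and}\quad R_{\mu\nu\gamma\omega}R^{\mu\nu\gamma\omega}\geq C^{-1}\theta^4.
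\]
Every past inextendible causal curve starting in $\{0\}\times\Bb_{1/2}$ stays in $|x|<1$, has $\tau\to\infty$, and has finite length. If it is a geodesic, it is incomplete.
\item If every point of $\Kc$ is subcritical, then $U\to(P_\infty,0,0)$ exponentially in $C^\ell(\Bb_1)$ for every $\ell$. The coordinate components of $A$, of the magnetic fields $B_j$ and of the electric densities $\sqrt{\det h}\,e^{2\lambda_j\cdot\phi}E_j^\sharp$ also converge in every $C^\ell(\Bb_1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Below, constants may depend on $M$ but not on $\ep$ or $T$, and $\ep_0\leq\eta$ is decreased finitely many times. By Sobolev's inequality, $|\partial u(0)|\leq C_{\rm Sob}M$. Set $M_1=2C_0(C_{\rm Sob}M+1)$, and let $T\in(0,\infty]$ be maximal such that a smooth solution exists on $\Dc_T$ and satisfies
\begin{equation}\label{boot}
|u(\tau,x)-u(0,x)|\leq\eta,\qquad |\partial u|\leq M_1e^{\delta\tau}.
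\end{equation}
That $T>0$ follows from Lemma \ref{local}. For each $x$, choose $P_0(x)\in\Kc$ realizing the distance in \eqref{hyp}; no regularity in $x$ is needed. Then (A) and (B) hold along every line of constant $x$, and $|U|\leq|u|\leq3$ because $|P_0|=1$.

\step{Decay of the error terms}
By \eqref{eY} and (A),
\begin{equation}\label{Xdec}
|X|\leq\ep_1e^{-3\sigma\tau}.
\end{equation}
Hence $\Dc_T$ is a region of the form \eqref{lens}, which gives uniqueness, and $|X||\partial U|\lesssim\ep_1e^{-2\sigma\tau}$. Now consider $y,z,v^{(0)},v^{(1)},\dots,\alpha,\Ac,\psi,\ts,\bs$ in this order. By \eqref{eY} and \eqref{etb}, each satisfies a linear ODE with damping at least $3\sigma$. Its source is bounded by a constant times $|X||\partial U|$ and the preceding quantities. Its initial value is $O(\ep_1)$, and so $\varrho\lesssim\ep_1e^{-2\sigma\tau}$.

\step{$C^0$ estimate}
Proposition \ref{lyap} with $\mu=C\sqrt\ep$ gives
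\begin{equation}\label{C0}
|P-P_0(x)|+|W|+\int|W|^2\,d\tau\lesssim\sqrt\ep
\end{equation}
along every line of constant $x$. Together with \eqref{Xdec} and the bound on $\varrho$, this proves (a) on $\Dc_T$ and improves the first bound in \eqref{boot} to $\eta/2$.

\step{$C^1$ estimate}
By Proposition \ref{high} and Sobolev's inequality, $\|u\|_{C^{\ell_0/2}}\lesssim\|u\|_{H^{\ell_0}}\lesssim e^{\ell_0\delta\tau}$. Two applications of \eqref{interpC} give
\[
\|u\|_{C^2}\lesssim e^{4\delta\tau},\qquad \|\hat X\|_{C^1}\lesssim\|\hat X\|_{C^0}^{1/2}\|u\|_{C^2}^{1/2}\lesssim\sqrt\ep\,e^{2\delta\tau}.
\]
We now differentiate the unsymmetrized system \eqref{hatB}. Since $4\delta=\sigma$,
\begin{equation}\label{dueq}
\bigl|\dt\partial u-\hat{\mathsf Q}'(u)\partial u\bigr|\lesssim e^{-2\sigma\tau}\bigl(|\partial\hat X||\partial u|+|\hat X||\partial^2u|\bigr)\lesssim\sqrt\ep\,e^{-\sigma\tau}.
\end{equation}
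By (B) and Duhamel's formula, $|\partial u|\leq C_0e^{\delta\tau}(C_{\rm Sob}M+C\sqrt\ep)\leq\frac12M_1e^{\delta\tau}$.

\step{Global existence}
Suppose $T<\infty$. Proposition \ref{high} and the equations bound all derivatives of $U$ on $\Dc_T$. The matrix $X$ remains invertible because it solves a linear ODE, and $\ln N$ and $\phi$ are controlled by \eqref{gauge}. The solution therefore extends smoothly to $\tau=T$, where it induces initial data. Lemma \ref{local} continues it to a larger region $\Dc_{T'}$. The junction is smooth, because the evolution equations determine all $\tau$-derivatives from the data. As both bounds in \eqref{boot} were improved, this contradicts the maximality of $T$.

\step{Pointwise limits}
By \eqref{mono} and \eqref{C0}, $|\dt P|\lesssim|W|^2+\varrho$ is integrable, so $P_\infty(x)$ exists. By \eqref{shell}, $|W|^2$ converges to $-\Gc(P_\infty,P_\infty)$, and this limit vanishes because $|W|^2$ is integrable. Since $\theta^{-1}(k_{ab},\dot\phi)=P/\tr K$, we obtain (b).

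\step{Curvature blow-up and incompleteness}
By \eqref{gauge} and (A), $N\leq N(0,x)e^{-\tau/2}$, which gives the bound on $\theta=\tr K/N$. The Gauss and Codazzi equations and \eqref{Ein} give, up to errors $O(|W|+\varrho)$,
\[
N^2R_{abcd}=K_{ac}K_{bd}-K_{ad}K_{bc},\qquad N^2R_{0abc}=0,\qquad N^2R_{0a0b}=N^2(R_{cacb}-\mathrm{Ric}_{ab})=(HK)_{ab}.
\]
If $p_a$ are the exponents of $P_0(x)$, it follows that
\[
\theta^{-4}R_{\mu\nu\gamma\omega}R^{\mu\nu\gamma\omega}=4\sum_{a<b}p_a^2p_b^2+4\sum_ap_a^2(1-p_a)^2+O(\sqrt\ep).
\]
This is bounded below by a positive constant, since $\frac1n\leq\max_ap_a\leq1-4\sigma$.

A causal curve satisfies $|dx/d\tau|\leq|X|$ and has length at most $\int N\,d\tau$. By \eqref{Xdec}, its spatial displacement is $O(\ep)$, which proves the statements about such curves. For a causal geodesic with tangent $\mathsf e(e_0+\zeta_ae_a)$, $|\zeta|\leq1$, the affine parameter is $\int(N/\mathsf e)\,d\tau$, and the geodesic equation gives
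\[
\frac{d}{d\tau}\ln\frac N{\mathsf e}=-\tr K-K_{ab}\zeta_a\zeta_b+2\alpha_a\zeta_a.
\]
The Kasner relations imply that $\min_ap_a\geq-(1-n^{-2})^{1/2}$. The right-hand side is therefore at most $-c$, and (c) follows.

\step{The subcritical case}
Here we choose $\sigma$ from the outset so that also $\Ls\geq4\sigma$ on $\Kc$. Then \eqref{Weq} and (a) give $|W|\lesssim e^{-2\sigma\tau}$, and hence $|\dt P|\lesssim e^{-2\sigma\tau}$. Fix $(\tau_1,x)\in\Dc_\infty$ and put $u_1=(P(\tau_1,x),0,0)$. Then $|u(\tau,x)-u_1|\lesssim e^{-\sigma\tau}$ for $\tau\leq\tau_1$.

The matrix $\hat{\mathsf Q}'(u_1)$ annihilates the $P$-directions, and its $(W,Y)$-block has spectrum in $(-\infty,-\sigma]$. Its exponential is thus bounded for positive times, uniformly in $u_1$. Applying Gronwall's inequality to \eqref{dueq} now gives $|\partial u|\lesssim1$.

Proposition \ref{high} with $\delta'=0$ shows that every $C^\ell$ norm of $u$ is $O(e^{\beta\tau})$. Here and in the rest of the proof, constants depend on $\ell$ and on higher norms of the data. Interpolating by \eqref{interpC} between $C^0$ and a sufficiently high norm, we obtain $\|(W,Y)\|_{C^\ell}\lesssim e^{-\sigma\tau}$ for all $\ell$. By \eqref{eK} and \eqref{epi}, the same holds for $\dt P$.

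Finally, by \eqref{gauge}, the families $\Theta=(e^{-\lambda_j\cdot\phi}e^I)_{|I|=r_j-1}$ and $\Theta=(Ne^{\lambda_j\cdot\phi}e_I)_{|I|=r_j}$ solve $\dt\Theta=-\Ls(P)\Theta$, with the electric and the magnetic block of $\Ls$ respectively. By induction on $\ell$, their coordinate components are $O(e^{-2\sigma\tau})$ in every $C^\ell$. The expressions differentiated on the right of \eqref{maxwell} are, up to a $\tau$-independent factor, contractions of these families with $\Ec_j$ and $\Bc_j$. The current term is a $\tau$-independent multiple of $J(\phi,\psi_a)X_a^i$. Hence $\dt A=NE_0$ and the right-hand sides of \eqref{maxwell} decay exponentially in every $C^\ell$, which completes the proof of (d).
\end{proof}

\begin{cor}\label{closed}
Suppose $\Sigma$ is a closed manifold with finitely many coordinate balls $\Bb_2$ whose subsets $\Bb_{1/2}$ cover $\Sigma$. Suppose data and a lapse on $\Sigma$ satisfy \eqref{hyp} in each ball, for some frame there, with $\ep_0$ now depending also on the atlas. Then the solution exists on $[0,\infty)\times\Sigma$, and the conclusions of Theorem \ref{main} hold over each $\Bb_{1/2}$. This region is the entire past of $\Sigma$ in the maximal globally hyperbolic development, and it admits no $C^2$ extension to the past.
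\end{cor}
\begin{proof}
Changes of the initial frame and of the spatial coordinates preserve the gauge and act independently of $\tau$. There is an $R>0$, depending only on the atlas, such that any point common to two of the sets $\Bb_{1/2}$ has a coordinate ball of radius $2R$ inside both sets $\Bb_1$. For small $\ep_0$, \eqref{Xdec} and Remark \ref{uniq}(i) show that the two solutions agree over the ball of radius $R$. The local solutions therefore patch together. The compact slices of constant $\tau$ are Cauchy hypersurfaces. By (c), the curvature is unbounded along every past inextendible causal geodesic, which rules out extensions.
\end{proof}

\section{Applications}\label{apps}

\subsection{Stability of the Kasner solutions}
In this subsection and the next, $V=0$. We call the Kasner solution \eqref{Kasner} \emph{stable} if, for all $t_0,\eta'>0$, its data at $t=t_0$ have a $C^\infty$ neighbourhood with the following property. All data in it, with initial lapse $t_0$, generate solutions in harmonic gauge on $[0,\infty)\times\T^n$ for which the suitably ordered eigenvalues of $k/\theta$ and the vector $\dot\phi/\theta$ stay within $\eta'$ of $p$ and $q$.

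\begin{thm}\label{class}
Suppose $V=0$.
\begin{enumerate}[(a)]
\item If $(p,q)$ is admissible, then the Kasner solution is stable, and its small perturbations satisfy the conclusions of Corollary \ref{closed} from some time on.
\item If the scalars are neutral and some wall is negative at $(p,q)$, then the Kasner solution is not stable.
\end{enumerate}
In particular, in a subcritical theory with neutral scalars, a Kasner solution outside the finite set of Lemma \ref{alg}(c) is stable if and only if all the walls \eqref{walls} are non-negative.
\end{thm}

For part (b), we embed the classical single-wall bounce \cite{BKL,DHN} in data on the torus. Given a wall $w$, let $\hat W$ be a corresponding unit vector of the standard basis. We extend $w$ to $\mathbb P$ by $w(\xi)=\ip{\Ls(\xi)\hat W}{\hat W}$, which depends only on the diagonal part of $\xi$. Define the diagonal element $w^\sharp$ by $\Gc(w^\sharp,\cdot)=w$, and put $\kappa=w(w^\sharp)$.

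\begin{lem}\label{bounce}
Suppose the scalars are neutral, $P^0=(p,q)$ is a Kasner point, and $s_0>0$ is such that
\[
H(P^0+sw^\sharp)>0\quad\text{and}\quad 2w(P^0)+\kappa s<0\qquad\text{for }0\leq s\leq s_0.
\]
Then, for all sufficiently small $t_0$, there are data and frames on $\T^n$ arbitrarily $C^\infty$-close to those of the Kasner solution at $t=t_0$, two points $x_\pm$, and a time $T$, with the following property. Any solution on $[0,T]\times\T^n$ with these data and initial lapse $t_0$ satisfies, along $x=x_\pm$,
\begin{equation}\label{ansatz}
P=P(0,x_\pm)+s(\tau)w^\sharp,\qquad W=\pm\omega(\tau)\hat W,\qquad s(\tau)=\int_0^\tau\omega^2\,d\tau',
\end{equation}
where $\omega>0$ and $s(T)=s_0$.
\end{lem}
\begin{proof}
Let $f$ be a smooth function on the circle with $f'=1$ on $[-1,1]$ and $f'=-1$ on the antipodal interval, and let $\gamma>0$ be small. Starting from the Kasner data with coframe $e^d=t_0^{p_d}dx^d$, we make one of the following changes.
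\begin{itemize}
\item If $w$ is a gravitational wall, its indices $a,b,c$ are distinct, because $w(P^0)<0$ and $H(P^0)>0$. Replace $e^c$ by $e^c+\gamma f(x^a)e^b$.
\item If $w$ is a magnetic wall, pick $a\in I$ and set $B_j=\gamma f'(x^a)e^I$. This form is exact.
\item If $w$ is an electric wall, pick $a\notin I$ and set $E_j=\gamma f'(x^a)e^I$. This form is divergence free.
\end{itemize}
For $j=0$, the fields and the potential take values in a fixed line in $\mathfrak g$. In each case, $W$ is a constant multiple of $\gamma f'(x^a)\hat W$, and $\ts$, $\bs$, $\alpha$ and $\psi$ vanish. Now increase the $a$-th diagonal entry of $K$ by $|W|^2/(2(1-p_a))$. Then $\Gc(P,P)+|W|^2=0$, which is \eqref{ham} by \eqref{ricci} and \eqref{GG}. Both sides of \eqref{mom} vanish, because $K$ is diagonal, only its $a$-th entry varies, this entry depends only on $x^a$, and the non-zero components of $\Gamma$ have distinct indices.

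Choose $x_\pm$ in the middle of the two slabs on which $f'$ is constant, labelled so that $W(0)=\pm\omega_0\hat W$ there with $\omega_0>0$. On each slab, insert the $x$-independent ansatz \eqref{ansatz}, with $\alpha=\psi=0$, into \eqref{sysA}. The terms added from \eqref{mom} vanish as before, and so do all terms involving $J$, a commutator in $\mathfrak g$, or the action of $\mathfrak g$ on $\R^m$. By the computation in Proposition \ref{wallid}, the system reduces to $\omega'=-w(P)\omega$, together with decoupled linear ODEs for $X$, $y$, $z$ and $\Ac$. Hence $\omega>0$ and
\[
s'=\omega^2=\omega_0^2-s\bigl(2w(P(0,x_\pm))+\kappa s\bigr).
\]
For small $\gamma$, $s$ reaches $s_0$ at a finite time $T$, and $H\geq\sigma'$ on $[0,T]$ with $\sigma'>0$ independent of $t_0$ and $\gamma$. Thus $|X|\lesssim t_0^{1-\max p_d}e^{-\sigma'\tau}$. For small $t_0$, Remark \ref{uniq}(i) applies with $R=\frac12$ and $\sigma=\sigma'$.
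\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
(a) Take $\Kc=\{(p,q)\}$. For the Kasner solution, $U$ is independent of $x$ and tends to $((p,q),0,0)$, because the coefficients \eqref{damp} are positive. Fix $M$ larger than the $H^{\ell_0}(\Bb_2)$ norm of this limit. Given $\ep'\in(0,\ep_0)$, the Kasner solution satisfies $\|U\|_{H^{\ell_0}}<M$ and $\ep<\ep'$ at some time $\tau_1$. By Remark \ref{uniq}(ii), nearby solutions remain close to it on $[0,\tau_1]$ and satisfy the same bounds at $\tau_1$. We apply Corollary \ref{closed} from that time on. Since $\ep'$ is arbitrary, Theorem \ref{main}(a) gives stability.

(b) Let $w$ be a wall that is negative at $P^0=(p,q)$. By Lemma \ref{alg}(b), $H(P^0)>0$, so Lemma \ref{bounce} applies with some small $s_0$. If the Kasner solution were stable, the solutions with these data would be global for small $\gamma$. As $\gamma\to0$, the quantity
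\[
\theta^{-2}(|k|^2+|\dot\phi|^2)-1=\Gc(P,P)/(\tr K)^2
\]
would tend to zero uniformly. At $(T,x_+)$, however, $P$ tends to $P^0+s_0w^\sharp$, where $\Gc(P,P)=s_0(2w(P^0)+\kappa s_0)\neq0$.
\end{proof}

\begin{rem}
For $n=3$ and a single scalar field with no forms, the walls are $2p_a$ and $1-p_a$. Each wall $p_a=0$ contains a circle of Kasner points, so the proof of Lemma \ref{alg}(c) shows that only the flat points are exceptional. A non-flat Kasner solution is thus stable exactly when all $p_a\geq0$. The case of strict inequalities is the theorem of \cite{FRS}.
\end{rem}

\subsection{Stable formation of spikes}
The next result shows that the convergence in Theorem \ref{main}(b) need not be uniform. It applies, for example, to the Einstein--scalar field equations with $n=3$ and $p=(0,p_2,p_3)$, where $p_2,p_3>0$.

\begin{thm}\label{spikes}
Suppose $V=0$, the scalars are neutral, and $P_0$ is an admissible diagonal Kasner point with $\dim\ker\Ls(P_0)=1$. Then, for all sufficiently small $\mu>0$, there is a non-empty $C^\infty$-open set of data on $\T^n$ to which Corollary \ref{closed} applies and for which the smallest eigenvalue $w_\infty(x)$ of $\Ls(P_\infty(x))$ takes both signs and satisfies
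\[
|w_\infty(x)|=\mu+O(\mu^2)\quad\text{for all }x\in\T^n.
\]
In particular, the limiting Kasner exponents $(p,q)$ are discontinuous functions of $x$.
\end{thm}
\begin{proof}
Let $\hat W$ span the kernel, and let $w$ be its wall. Write $w^\sharp=c'P_0+\zeta$ with $\zeta$ trace-free. Since $w(P_0)=0$, we have $\Gc(\zeta,P_0)=0$ and $\kappa=w(\zeta)=|\zeta|^2$. If $\zeta=0$, then $w=c'\Gc(P_0,\cdot)$. Evaluating this at $\xi_0$ gives $c'>0$, whereas evaluating it at $(\id,0)$ gives $c'\leq0$. Hence $\kappa>0$. As $\zeta$ is tangent to the sphere of diagonal Kasner points, there are such points $P_\mu=P_0+O(\mu)$ with $w(P_\mu)=-\mu$.

Take the data of Lemma \ref{bounce} for $P^0=P_\mu$ and $\kappa s_0=\frac32\mu$. Choose $t_0$ and then $\gamma$ so small that $\|U(0)-(P_\mu,0,0)\|_{C^{\ell_0}}<\mu^4$. We consider all data sufficiently close to these, with lapse $t_0$ and a nearby frame. Corollary \ref{closed} applies with $\Kc=\{P_0\}$, and gives $\varrho\lesssim\mu^4e^{-2\sigma\tau}$. By Proposition \ref{lyap},
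\[
|P-P_0|+|W|+\int_0^\infty|W|^2\,d\tau\lesssim\mu.
\]

Write $W=\omega\hat W+W^\perp$ and $s(\tau,x)=\int_0^\tau\omega^2\,d\tau'$. By \eqref{Weq}, $\dt W=-\Ls(P_0)W+O(\mu|W|+\varrho)$, and $\Ls(P_0)$ is positive definite on $\hat W^\perp$. Duhamel's formula and Young's convolution inequality yield
\[
|W^\perp|\lesssim\mu^2,\qquad \int_0^\infty|W^\perp|^2\,d\tau\lesssim\mu^3,\qquad \int_0^\infty|W||W^\perp|\,d\tau\lesssim\mu^2.
\]
Let $\Delta=P-P_\mu-sw^\sharp$. Integrating \eqref{mono} gives $|\Delta|\lesssim\mu^2$. For $\xi=P_0$ the cross terms vanish, so $|\Gc(\Delta,P_0)|\lesssim\mu^3$. Consequently $\Gc(P,P)=-2\mu s+\kappa s^2+O(\mu^3)$, and \eqref{shell} becomes
\begin{equation}\label{parab}
\dt s=\omega^2=s(2\mu-\kappa s)+O(\mu^3).
\end{equation}
Since $\omega\to0$, the limit $\kappa s(\infty,x)$ equals $0$ or $2\mu$ up to $O(\mu^2)$. First order perturbation theory for the simple eigenvalue of $\Ls(P_0)$ gives
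\[
w_\infty(x)=w(P_\infty(x))+O(\mu^2)=-\mu+\kappa s(\infty,x)+O(\mu^2)=\pm\mu+O(\mu^2).
\]

By Lemma \ref{bounce} and Cauchy stability, $\kappa s(\tau,x_\pm)$ exceeds $\frac54\mu$ at a finite time, and $\pm\omega(\tau,x_\pm)>0$ until then. In particular, $w_\infty(x_\pm)>0$. Suppose that $w_\infty>0$ everywhere. Then for each $x$ there is a time $\tau(x)$ at which $\kappa s=\mu$. By \eqref{parab}, $\dt s=\omega^2>0$ there, so $\tau(x)$ is unique and continuous in $x$. Thus $\omega(\tau(x),x)$ is a continuous, nowhere vanishing function on $\T^n$ with opposite signs at $x_\pm$, which is impossible.
\end{proof}

\subsection{The Einstein--Yang--Mills--Higgs equations}
Finally, let $m\geq1$, let $F_0$ be the only form, and let $\lambda_0=0$. We take $V$ to be any invariant polynomial, which allows for a cosmological constant and a Higgs potential.

\begin{thm}\label{YMH}
Suppose $(\Sigma,h)$ is a closed Riemannian $n$-manifold, $A$ is a smooth connection on $\Sigma\times\mathsf G$ with curvature $B_0$, and $\mathbf u:\Sigma\to\R^m$ is smooth with $|\mathbf u|=1$. Then, for every sufficiently large constant $\theta$, the fields $h$, $A$ and
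\[
k=\tfrac\theta nh,\qquad \phi=0,\qquad E_0=0,\qquad \dot\phi=\bigl(\tfrac{n-1}n\theta^2+\bar R-|B_0|^2-2V(0)\bigr)^{1/2}\mathbf u
\]
are initial data. These data, and all data sufficiently $C^\infty$-close to them, satisfy the conclusions of Corollary \ref{closed}, including Theorem \ref{main}(d).
\end{thm}
\begin{proof}
Since $\phi=0$ and $E_0=0$, the Gauss law and \eqref{mom} hold trivially, and $\dot\phi$ was chosen to solve \eqref{ham}. Let $\Kc=\{(\frac1n\id,q)\,|\,|q|^2=\frac{n-1}n\}$. On $\Kc$, the walls take the values $\frac{n-1}n$, $\frac1n$ and $\frac{n-2}n$, and $\nu_l=0$. Hence $\Kc$ consists of admissible, subcritical points. With $N=1/\theta$ and fixed charts and frames, $U(0)$ converges smoothly to $\bigl((\frac1n\id,(\frac{n-1}n)^{1/2}\mathbf u),0,0\bigr)$ as $\theta\to\infty$. For a suitable $M$ and all large $\theta$, \eqref{hyp} therefore holds with strict inequalities, and so it also holds for nearby data.
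\end{proof}

\appendix

\section{Calculus inequalities}
Besides Sobolev's inequality, we use the following standard estimates for smooth functions on a ball, where $0\leq\ell'\leq\ell$ and $\ell\geq1$; see \cite{AF} and \cite[Ch.~13]{Taylor}. By scaling, the constants are uniform for radii in $[1,2]$.
\begin{gather}
\|f\|_{C^{\ell'}}\lesssim\|f\|_{C^0}^{1-\ell'/\ell}\|f\|_{C^\ell}^{\ell'/\ell},\label{interpC}\\
\|f\|_{H^{\ell'}}\lesssim\|f\|_{L^2}^{1-\ell'/\ell}\bigl(\|f\|_{L^2}+\|\partial^\ell f\|_{L^2}\bigr)^{\ell'/\ell},\label{interpH}\\
\|\partial^{\ell'}f*\partial^{\ell-\ell'}f\|_{L^2}\lesssim\|f\|_{L^\infty}\|f\|_{H^\ell}.\label{prod}
\end{gather}

\section{Local existence}

\begin{lem}\label{local}
Suppose smooth initial data, a lapse and a frame are given on $\Bb_{r(0)}$, where $r$ is smooth and $r'(0)<-\sup|X|$. Then, for some $T>0$, they generate a smooth solution in harmonic gauge on $\{0\leq\tau\leq T,\ |x|\leq r(\tau)\}$. For data on $\T^n$, the same holds on $[0,T]\times\T^n$.
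\end{lem}
\begin{proof}
We follow the classical wave coordinate argument \cite[Ch.~VI]{CB}, and explain how the matter is included. Let $e_0$ be the unit normal to the level sets of $x^0$. Treat $\phi$, a one-form $\Psi$, the $F_j$, and a potential $A$ with $A(e_0)=0$ as independent unknowns, and write $\Psi$ for $D\phi$ in the field equations. With $F_A$ the curvature of $A$, let $\Omega$ run over the forms
\[
F_A-F_0,\qquad D\phi-\Psi,\qquad DF_0,\qquad D\Psi-F_0\phi,\qquad dF_j\quad(j\geq1),
\]
and the Hodge duals of the residuals of the divergence equations in \eqref{sca} and \eqref{forms}. We impose the reduced Einstein equations together with $\iota_{e_0}\Omega=0$. In an orthonormal frame, the principal part for each of $\Psi$ and $F_j$ is $e_0B=e^a\wedge e_aE$, $e_0E=\iota_ae_aB$, and that for $\phi$ and $A$ is $e_0$. The coefficients involve at most first derivatives of $g$. The coupled system is therefore symmetric hyperbolic. After extending the data arbitrarily, it has a smooth solution near the closed ball \cite[Ch.~16]{Taylor}.

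By the constraints, each $\Omega$ vanishes on the initial ball. By Cartan's formula, $\iota_{e_0}\Omega=\iota_{e_0}D\Omega=0$ implies $\mathcal L_{e_0}\Omega=0$. This applies to $F_A-F_0$ and $D\phi-\Psi$, so these forms vanish in the domain of dependence, and hence so do $DF_0$ and $D\Psi-F_0\phi$. It also applies to the forms with $j\geq1$, which are closed. The form belonging to \eqref{sca} has top degree, so it vanishes outright. The remaining Yang--Mills form then satisfies $D\Omega=0$, by \eqref{sca} and the invariance of $V$ and the $\lambda_j$. Thus all matter equations hold in the domain of dependence. The energy-momentum tensor is then divergence free, and the wave coordinate condition propagates in the usual way.

Finally, solve $\Box_g\tau=0$ with $\tau=0$ and $e_0\tau=1/N$ initially. Transport the spatial coordinates along $\nabla\tau$, and obtain the frame and the gauge $A(\dt)=0$ from ODEs. By the assumption on $r'(0)$, the stated region lies in the domain of dependence of the ball when $T$ is small.
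\end{proof}

\end{document}
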